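\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dA}{\,\mathrm{d}\mathcal{A}}
\newcommand{\gap}{\mathfrak{g}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

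\title{Spectral decorrelation and white noise for deformed Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a complex Wigner matrix. We determine how fast the local bulk spectra of $W+D_1$ and $W+D_2$ become independent as the deterministic deformations move apart. The covariance of smooth local statistics is at most $N^\epsilon[\Tr(D_1-D_2)^2]^{-2}$, the exponent is optimal, and a corresponding bound holds for all mixed moments. When $D$ ranges over a surface, these statistics fluctuate as a Gaussian white noise whose intensity is universal in an explicit metric. For entries with a smooth density we prove the same for the Berry curvature of a bulk eigenvector. This verifies the universality hypothesis of Walker and Wilkinson on Chern numbers for non-Gaussian disorder with deterministic parameter dependence.
\end{abstract}

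\maketitle

\section{Introduction}

\subsection{Main results}
A small change of a large Hermitian matrix can erase all memory of its eigenvectors. For random matrices this was made precise by Cipolloni, Erd\H os, Henheik and Kolupaiev \cite{CEHK}. If $W$ is an $N\times N$ Wigner matrix and $D_1,D_2$ are bounded, traceless and deterministic, then the bulk eigenvectors of $W+D_1$ and $W+D_2$ satisfy
\begin{equation}\label{eq:i1}
|\av{u_i^1,u_j^2}|^2\le \frac{N^\epsilon}{1+\Tr(D_1-D_2)^2}
\end{equation}
with very high probability. Behind this geometric statement lies a probabilistic one: the two spectral resolutions should become \emph{independent}, although they are functions of the same randomness. We find the rate at which this happens and prove the central limit theorem that comes with it.

Our first main result (Theorem \ref{thm:dec}) concerns smooth local statistics $F_1,F_2$ of the two spectra. It gives
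\begin{equation}\label{eq:i2}
|\Cov(F_1,F_2)|\le \frac{N^\epsilon}{[1+\Tr(D_1-D_2)^2]^2},
\end{equation}
together with its analogue for any number of deformations. The exponent $2$ cannot be improved.

In our second main result (Theorem \ref{thm:wn}) the deformation $D(x)$ runs over a closed surface $\Sigma$. By \eqref{eq:i1} the correlation length in $x$ is $N^{-1/2}$, so a single sample of $W$ should contain about $N$ independent copies of the local spectrum. We show that
\begin{equation}\label{eq:i3}
\sqrt N\,(F_x-\E F_x)\ \Longrightarrow\ \sigma_F\times\text{white noise on }(\Sigma,\mathcal A).
\end{equation}
Here $\mathcal A$ is an explicit area measure, and $\sigma_F$ depends neither on the deformations nor on the law of $W$. The same holds for the Berry curvature \cite{Berry}, which describes how an eigenvector turns as $x$ moves. The integral of the curvature is the Chern number $c_k$ of the eigenvector, the integer behind quantized Hall conductance \cite{TKNN}. For entries with a smooth density we obtain
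\begin{equation}\label{eq:i4}
\frac{c_k}{\sqrt{N\mathcal A(\Sigma)}}\ \Longrightarrow\ \mathcal N(0,\sigma^2)
\end{equation}
with an absolute constant $\sigma>0$.

\subsection{Previous related results}
Asymptotic independence of local spectra was obtained in \cite{CLT,quench} by coupling weakly correlated Dyson Brownian motions, and \cite[Remark 2.8]{CEHK} notes that \eqref{eq:i1} extends that argument to general deformations. It gives an error $N^{-c}$ with a small exponent. This suffices for a law of large numbers over the parameter, the \emph{quenched universality} of \cite{quench}. It does not reach the fluctuations, for which the covariance has to be summable. The decay \eqref{eq:i2} agrees with the prediction of Simons and Altshuler \cite{SA}.

Walker and Wilkinson \cite{WW} argued that the fluctuations of Chern numbers in complex quantum systems are universal. The area law for the variance and the Gaussian distribution were studied heuristically and numerically in \cite{GW,SWG}; see \cite{HKGG} for winding numbers in a solvable chiral model. These works use Gaussian matrix fields, for which the law is unitarily invariant and every change of the parameter brings in fresh randomness. Neither feature is present here.

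Our inputs are local laws \cite{AEK,EKS}, the Eigenstate Thermalization Hypothesis (ETH) for deformed Wigner matrices \cite{equi}, and the results of \cite{CEHK}. For Theorem \ref{thm:wn} we also use the homogenization theorem of \cite{LSY}. Three intermediate steps have known relatives. Gap relaxation at the optimal rate was proved in \cite{Bou} for generalized Wigner initial data, by a different method. Thermalization with a small Gaussian component was studied in \cite{Ben,CEH}. Joint Gaussianity of finitely many overlaps was proved in \cite{BC} for $D=0$.

\subsection{Local symmetries of the eigenbasis}
Both proofs exploit that the law of the matrix hardly changes when neighbouring eigenvectors are permuted or rotated.

The gradient of a gap statistic is a combination of differences $P_i-P_k$ of eigenprojections, and such a difference changes sign when the two eigenvectors are exchanged. Together with ETH, this shows that averaging over a Gaussian component of variance $\tau$ reduces the fluctuation of the statistic to $(N\tau)^{-1}$. On the other hand, \eqref{eq:i1} shows that mixed moments depend smoothly on the amount of independent noise in each factor, up to the scale $N^{-1}\Tr(D_1-D_2)^2$. Polynomial extrapolation to zero noise gives \eqref{eq:i2}.

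The Berry curvature is singular at small gaps and needs another argument. We show that it is exactly the divergence of a vector field that rotates the eigenvector. Two Gaussian integrations by parts then produce the square of \eqref{eq:i1}. This use of Stein's method is in the spirit of \cite{NPR,Pri}. Small gaps are controlled by the concavity of sums of eigenvalues, and $\sigma>0$ follows from Beck's Fourier argument in discrepancy theory \cite{Beck}.

\subsection*{Notations and conventions}
We write $\av A=N^{-1}\Tr A$, and $\|A\|,\|A\|_2,\|A\|_1$ for the operator, Hilbert--Schmidt and trace norms. Gradients and divergences on the space of Hermitian matrices refer to the scalar product $\Tr XY$, and $\partial_X$ is the derivative in direction $X$. The eigenvalues of a matrix $H$ are $\lambda_1\le\dots\le\lambda_N$. Its eigenvectors $u_i$ carry independent uniform phases, $P_i=u_iu_i^*$, and $G(z)=(H-z)^{-1}$. We put $X_{ij}=\av{u_i,Xu_j}$; matrix indices $a,b$ refer to the standard basis. Unless stated otherwise, GUE entries have variance one over the dimension.

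An event holds \emph{with very high probability} (w.v.h.p.) if its complement has probability $O(N^{-C})$ for every $C$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le N^\epsilon Y$ w.v.h.p.\ for every $\epsilon>0$. For variables with polynomially bounded moments, such bounds pass to conditional expectations and to integrals over parameters. We use this without comment.

\section{Main results}

\begin{assumption}\label{ass:W}
$W$ is Hermitian with independent entries up to symmetry, $\sqrt NW_{aa}\sim\chi_{\rm d}$ and $\sqrt NW_{ab}\sim\chi_{\rm od}$ for $a>b$. Both variables are centered, have unit variance and finite moments of all orders, and $\E\chi_{\rm od}^2=0$.
\end{assumption}

For Hermitian $D$ let $M=M^D(z)$ solve $-M^{-1}=z-D+\av M$ with $\Im M\,\Im z>0$. Let $\rho_D(E)=\pi^{-1}\av{\Im M^D(E+\ii0)}$, and define the quantiles $\gamma_k=\gamma_k^D$ by $\int_{-\infty}^{\gamma_k}\rho_D=k/N$. We fix $\kappa>0$ and call $k$ a \emph{bulk index} for $D$ if $\rho_D(\gamma_k)\ge\kappa$.

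\subsection{First main result: Optimal spectral decorrelation (Theorem \ref{thm:dec})}

\begin{definition}[Local statistics]\label{def:F}
Fix $g\in C_c^\infty(\R,\R^q)$ and $O\in C_c^\infty(\R^q)$ such that $g_1\ge0$, $g_1(0)>1$ and $O(y)=0$ for $y_1\ge1$. The \emph{local statistic} of $H$ at index $k$ and scale $\rho\in[\kappa,1]$ is
\[
F(H)=O\Big(\sum_{i\ne k}g\big(N\rho(\lambda_i-\lambda_k)\big)\Big).
\]
\end{definition}

The condition on the first coordinate makes $F$ vanish when $\lambda_k$ is nearly degenerate, so $F$ is a smooth function of $H$. The support of $g_1$ can be arbitrarily small. Hence these statistics determine the limiting law of the spectrum seen from $\lambda_k$.

\begin{theorem}[Optimal spectral decorrelation]\label{thm:dec}
Let $W$ satisfy Assumption \ref{ass:W}, and fix $p\ge2$ and $\epsilon>0$. For $l=1,\dots,p$ let $D_l$ be deterministic, Hermitian and traceless with $\|D_l\|\le\kappa^{-1}$, and let $F_l$ be a local statistic of $W+D_l$ at a bulk index. Then, for large $N$,
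\begin{equation}\label{eq:dec}
\Big|\E\prod_{l=1}^p(F_l-\E F_l)\Big|\le N^\epsilon\prod_{l=1}^p\frac1{1+\min_{l'\ne l}\Tr(D_l-D_{l'})^2},
\end{equation}
uniformly in the deformations, indices and scales.
\end{theorem}

\begin{remark}[Optimality]
Let $W,D_1,D_2$ be independent GUE matrices (traces do not affect $F$), and $F_l=F(W+D_l)$ with $k=\lfloor N/2\rfloor$. Take $q=1$ and $g$ even, with $g$ and $O$ nonincreasing and nonconstant on $[0,\infty)$. Then $\E\Tr(H\nabla F)\gtrsim1$ for $H=W+D_1$, and integration by parts gives $\Cov(F_1,\Tr W^2)=\frac1{2N}\E\Tr(H\nabla F)$. Since $\Var\Tr W^2=2$,
\[
\E\Cov(F_1,F_2\mid D_1,D_2)=\Var\E[F_1\mid W]\gtrsim N^{-2}.
\]
So \eqref{eq:i2} fails with any exponent larger than $2$.
\end{remark}

\subsection{Second main result: White noise in parameter space (Theorem \ref{thm:wn})}
Fix a closed oriented Riemannian surface $\Sigma$ with distance $d$.

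\begin{assumption}\label{ass:D}
$D$ is a smooth map from $\Sigma$ to the traceless Hermitian matrices. It satisfies $\|D\|_{C^2}\le\kappa^{-1}$ in operator norm and $\av{(D(x)-D(y))^2}\ge\kappa\,d(x,y)^2$, and $k$ is a bulk index for every $D(x)$.
\end{assumption}

\begin{example}\label{ex}
Let $f$ be a fixed embedding of $\Sigma$ in a Euclidean space, let $U_a$ be independent GUE matrices, and let $N/4\le k\le3N/4$. The spectrum of $\sum_af_a(x)U_a$ is close to a semicircle law uniformly in $x$. So, for small $\kappa$, the traceless part of this family satisfies Assumption \ref{ass:D} w.v.h.p.
\end{example}

Put $H(x)=W+D(x)$, $M=M^{D(x)}(\gamma_k+\ii0)$ and $\rho_x=\av{\Im M}/\pi$. With $\mathring A=A-\av{A\Im M}/\av{\Im M}$, define
\begin{equation}\label{eq:Q}
\mathcal Q_x(A,A')=\frac1{\pi^2}\Big(\av{\mathring A\,\Im M\,\mathring A'\,\Im M}-\frac12\Re\frac{\av{M^2\mathring A}\av{M^2\mathring A'}}{1-\av{M^2}}\Big).
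\end{equation}
This is $\rho_x^2$ times the ETH variance found in \cite{equi}. The metric $\mathcal Q_x(\dif D,\dif D)$ is uniformly comparable to the given one (Section \ref{app:win}). We denote its area measure by $\mathcal A$.

Let $F_x$ be the local statistic of $H(x)$ at index $k$ and scale $\rho_x$. If $W$ has a density, then almost surely $H(x)$ has simple spectrum for all $x$, because degenerate matrices have codimension three. The Berry curvature and the Chern number of $P=P_k$ are then
\[
\omega=\frac{\ii}{2\pi}\Tr(P\,\dif P\wedge\dif P),\qquad c_k=\int_\Sigma\omega\in\mathbf Z.
\]

\begin{theorem}[White noise limit]\label{thm:wn}
Let Assumptions \ref{ass:W} and \ref{ass:D} hold. Fix a bounded function $\varphi$ of bounded variation on $\Sigma$, and put $\mathcal A_\varphi=\int\varphi^2\dA$.
\begin{itemize}
\item[Part 1.] \textnormal{[Eigenvalues]} There is $\sigma_F\ge0$, depending only on $g$ and $O$, such that every moment of
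\[
\sqrt N\int_\Sigma\varphi(x)(F_x-\E F_x)\dA(x)
\]
differs by $o(1)$ from that of $\mathcal N(0,\sigma_F^2\mathcal A_\varphi)$. Moreover, $\sigma_F>0$ unless $\Var F_x\to0$.
\item[Part 2.] \textnormal{[Eigenvectors]} Assume also that $\chi_{\rm d}$ and $\chi_{\rm od}$ have positive smooth densities $p$ with $|\partial^\alpha p(x)|\le C_\alpha(1+|x|)^{C_\alpha}p(x)$ for all $\alpha$. There are absolute constants $\sigma,c>0$ such that $X_\varphi=N^{-1/2}\int_\Sigma\varphi\,\omega$ satisfies
\begin{equation}\label{eq:wn}
\big|\E X_\varphi^2-\sigma^2\mathcal A_\varphi\big|+d_{\rm W}\big(X_\varphi,\mathcal N(0,\sigma^2\mathcal A_\varphi)\big)\le N^{-c}
\end{equation}
for large $N$, where $d_{\rm W}$ is the Wasserstein distance.
\end{itemize}
\end{theorem}

The choice $\varphi=1$ gives \eqref{eq:i4}. Indicator functions give an area law for the Berry flux through a domain. The constants are limits of integrated covariances in a Gaussian model, see \eqref{eq:sigman}; we have no closed formula for them. We do not treat the real symmetric class or the spectral edges.

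\section{Preliminaries}\label{sec:pre}

Let $H=W+D$ with $\|D\|\lesssim1$, let $k$ be a bulk index, and define $\mathring A$ as above. Fix a small $c>0$ and call $i$ \emph{near} if $|i-k|\le cN$. The following estimates depend on the law of $W$ only through its moment bounds.

\begin{proposition}[Known estimates]\label{prop:known}
Let $A,A_1,A_2$ be deterministic and bounded.
\begin{itemize}
\item[(a)] \textnormal{\cite{AEK,EKS}} For $|\Re z-\gamma_k|\le c$ and $0\le\eta=\Im z\le10$, the matrix $M$ is bounded and Lipschitz in $(z,D)$, and $\Im M\sim1$. The quantile $\gamma_k$ is Lipschitz in $D$. If $\eta\ge N^{-1}$, then $\av{(G-M)A}\prec(N\eta)^{-1}$ and $G_{ab}\prec1$. For near $i$ we have $\lambda_i-\gamma_i\prec N^{-1}$.
\item[(b)] \textnormal{\cite[Theorem 2.7]{equi}, with (a)} For near $i,j$ we have $\mathring A_{ij}\prec N^{-1/2}+\delta_{ij}|i-k|/N$.
\item[(c)] \textnormal{\cite[Theorem 2.6]{CEHK}} The bound \eqref{eq:i1} holds for bounded traceless $D_1,D_2$ and bulk indices $i,j$.
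\item[(d)] \textnormal{\cite[Theorem 3.2]{CEHK}} Let $|z_l-\gamma_k|\le c$ and $|\Im z_l|=\eta\ge N^{-1+\epsilon}$ for $l=1,2$. Assume $\av{M_1A_1M_2^{(*)}}=\av{M_2A_2M_1^{(*)}}=0$, with the star present if $\Im z_1\Im z_2>0$. Then
\[
\av{G_1A_1G_2A_2}=\av{M_1A_1M_2A_2}+\frac{\av{M_1A_1M_2}\av{M_2A_2M_1}}{1-\av{M_1M_2}}+O_\prec\big((N\eta)^{-1/2}\big).
\]
\end{itemize}
\end{proposition}

\subsection{Gaussian components}
Let $B_r$ be Hermitian Brownian motion with $B_1$ a GUE matrix. Suppose that $H=Y+B_\tau$, where $N^{-1}\le\tau\le N^{-\epsilon}$ and $(Y-D)/\sqrt{1-\tau}$ is an independent Wigner matrix. As in \cite{equi}, we may condition on $B_\tau$, absorb it into the deformation, and apply (b) to the observable $B_\tau/\sqrt\tau$. By (a), $k$ remains a bulk index with $\kappa/2$ in place of $\kappa$. Since $Y=H-B_\tau$, subtracting a bounded random scalar from $Y$ gives a matrix $\mathring Y$ with
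\begin{equation}\label{eq:Y}
\mathring Y_{ij}\prec\sqrt{\tau/N}+\delta_{ij}|i-k|/N\qquad\text{for near }i,j.
\end{equation}
Given $Y$, the eigenvalues and eigenvectors of $H$ have a density proportional to
\begin{equation}\label{eq:dens}
\prod_{i<j}(\lambda_i-\lambda_j)^2\exp\Big(-\frac N{2\tau}\sum_i\lambda_i^2+\frac N\tau\sum_i\lambda_iY_{ii}\Big)
\end{equation}
with respect to Lebesgue and Haar measure.

We also use the method of characteristics; see \cite[Section 1.4]{CEHK} for its history. For $M=M(z)$ and $0\le r\le\tau$, put $z_r=z+(\tau-r)\av M$ and $G_r=(Y+B_r-z_r)^{-1}$. Then $\eta_r:=|\Im z_r|\sim|\Im z|+\tau-r$, the deterministic approximation of $G_r$ is $M$ for every $r$, and
\begin{equation}\label{eq:flow}
\dif G_r=-G_r\,\dif B_r\,G_r+\av{G_r-M}G_r^2\,\dif r,\qquad\av{G_r-M}\prec(N\eta_r)^{-1}.
\end{equation}

\subsection{Weighted norms}
With $\Theta=(1+N|H-\lambda_k|)^{-1}$, define
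\[
\|X\|_H=N\|\Theta^{1/2}X\Theta^{1/2}\|_2,\qquad|v|_H=\|\Theta^{-1/2}v\Theta^{-1/2}\|_2.
\]
The first norm measures a perturbation in units of the level spacing at $\lambda_k$. The second is submultiplicative. By rigidity, $\Theta_{ii}\prec(1+|i-k|)^{-1}$. For near indices we use (b), (c) and \eqref{eq:Y}, and for the others $\Theta_{ii}\lesssim1/N$. This gives
\begin{equation}\label{eq:norms}
\Tr\Theta\prec1,\qquad\|X\|_H\prec N\|X\|,\qquad\|\mathring A\|_H+\|\mathring Y\|_H\prec\sqrt N,
\end{equation}
and, for a second matrix $H'=W+D'$ with weight $\Theta'$ and $D,D'$ traceless,
\begin{equation}\label{eq:theta}
\theta:=\Tr\Theta\Theta'=\|\Theta^{1/2}\Theta'^{1/2}\|_2^2\prec\frac1{1+\Tr(D-D')^2}.
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:cross}
|\Tr Xv|\le N^{-1}\|X\|_H|v|_H,\qquad|\Tr vv'|\le\theta|v|_H|v'|_{H'},\qquad\|v\|_{H'}\le N\theta|v|_H.
\end{equation}
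For $H=H(x)$ and $H'=H(y)$ we write $\|\cdot\|_x$, $|\cdot|_x$ and $\theta_{xy}$. Note that $\int\theta_{xy}\dA(y)\prec N^{-1}$.

\begin{lemma}\label{lem:pert}
Let $\gap=1\wedge N\min_{i\ne k}|\lambda_i-\lambda_k|>0$. If $X$ is Hermitian and $\|X\|_H\le\gap/16$, then the gaps of $H+X$ at index $k$ are at least $\gap/(2N)$, and $P=P_k$ satisfies
\[
|\partial_{X_1}\cdots\partial_{X_j}P(H+X)|_H\le C_j\,\gap^{-j}\|X_1\|_H\cdots\|X_j\|_H,\qquad j\ge1.
\]
\end{lemma}

\begin{proof}
On the annulus $\gap/4\le N|z-\lambda_k|\le3\gap/4$ we have $\|\Theta^{-1/2}G\Theta^{-1/2}\|\le8N/\gap$. By a Neumann series, the same holds for $H+uX$, $0\le u\le1$, with $16$ in place of $8$. Now differentiate $P=-\frac1{2\pi\ii}\oint G\,\dif z$.
\end{proof}

\section{Exchange and extrapolation: Proof of Theorem \ref{thm:dec}}\label{sec:dec}

We use twice the finite difference bound
\begin{equation}\label{eq:extra}
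\Big|\phi(0)-\sum_{j=1}^Jc_j\phi(ju)\Big|\le u^J\sup_{[0,Ju]}|\phi^{(J)}|,\qquad c_j=(-1)^{j-1}\binom Jj,\quad\sum_jc_j=1.
\end{equation}

\subsection{Adding a Gaussian component}

\begin{lemma}\label{lem:struct}
Let $F$ be a local statistic and $j\ge1$. Then $\partial_{X_1}\cdots\partial_{X_j}F$ is an integral, against a measure of total variation $O((\Tr\Theta)^j)$, of products of traces $\Tr(\mathcal G_1X_{\alpha_1}\cdots\mathcal G_rX_{\alpha_r})$. Each $X_\alpha$ occurs once in each product, and the $\mathcal G$'s are functions of $H$ with $|\mathcal G|\le N\Theta$.
\end{lemma}

\begin{proof}
Fix $H$ and put $E=\lambda_k(H)$. For $f\in C_c^\infty$ we have $\partial_X\Tr f(N(H-E))=N\Tr f'(N(H-E))X$. The Helffer--Sj\"ostrand formula shows that all derivatives of this trace have the stated form, because $|G(E+\zeta/N)|\lesssim N\Theta/|\Im\zeta|$ for bounded $\zeta$. On the support of $F$ we have $\gap\gtrsim1$, so near $H$ the function $N(\lambda_k-E)$ is also such a trace. The chain rule finishes the proof, since undifferentiated traces are $O(\Tr\Theta)$.
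\end{proof}

We have $N\Theta\lesssim1+\sum_\eta\Im G(\lambda_k+\ii\eta)$, with the sum over dyadic $\eta\in[N^{-1},1]$. Hence $N\Theta_{aa}\prec1$. By a resolvent expansion this persists if boundedly many entries are changed by $O(N^{-1/3})$. Lemma \ref{lem:struct} therefore gives:
\begin{equation}\label{eq:entry}
\text{all derivatives of $F$ in the matrix entries are $O_\prec(1)$, uniformly under such changes.}
\end{equation}
These derivatives are also deterministically bounded by powers of $N$.

The next step is a version of moment matching \cite{TV}. Let $\mu$ be the law of $\chi_{\rm od}$. Choose a law $\nu$ with positive density and finite moments, whose moments of order at most two equal those of $\mu$ and whose third moments are twice those of $\mu$. For instance, add to a Gaussian suitable centered two-point variables of small variance in four directions. For small $t\ge0$ put $\vartheta=(1-t)^{-3/2}-1$. Let $W'$ have entry law $(1-\vartheta)\mu+\vartheta\nu$, with the same construction on the diagonal, and set
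\[
W^{(t)}=\sqrt{1-t}\,W'+B_t.
\]
Then $W^{(0)}$ has the law of $W$, and the first three moments of the entries do not depend on $t$.

Let $\Phi$ be a product of some of the $F_l$. We claim that $\partial_t^J\E\Phi(W^{(t)})\prec1$ for every $J$. By the Leibniz rule, there are $O(N^{2r})$ terms in which the derivatives fall on the laws of exactly $r$ entries. For a single normalized entry $\chi^{(t)}$ and $j\ge1$, the functional $f\mapsto\partial_t^j\E f(\chi^{(t)})$ annihilates cubic polynomials. By the heat equation, it is a bounded combination of polynomially weighted expectations of derivatives of $f$. We may thus subtract from $\Phi$ its cubic Taylor polynomial in each of the $r$ entries in turn. By \eqref{eq:entry}, the remainder and its derivatives in the normalized entries are $O_\prec(N^{-2r})$. This proves the claim.

Let $\Psi(t)$ be the centered mixed moment in \eqref{eq:dec}, computed for $W^{(t)}$. It is a polynomial in such expectations. So for any $\epsilon,C>0$ and large $J$, \eqref{eq:extra} gives
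\begin{equation}\label{eq:gft}
\Psi(0)=\sum_{j=1}^Jc_j\Psi(jN^{-\epsilon})+O(N^{-C}).
\end{equation}
For the rest of this section we therefore take $W=W^{(t)}$ with $t\sim N^{-\epsilon}$.

\subsection{Relaxation}
Write $H=Y+B_\tau$ as in Section \ref{sec:pre}, with $N^{-1}\le\tau\le t$.

\begin{lemma}\label{lem:HS}
Let $X$ be a $Y$-measurable Hermitian matrix with $\|X\|_2\le1$. Then $X_{ii}-X_{kk}\prec(1+|i-k|)^2/(N\tau)$ for near $i$.
\end{lemma}

\begin{proof}
Use \eqref{eq:flow} with $z=\gamma_k+\ii N^{-1+\epsilon'}$, where $\epsilon'>0$ is arbitrary. Put $\tilde X=X-\Tr(X\Im G_0)/\Tr\Im G_0$ and
\[
a_r=\Tr\tilde X\Im G_r,\qquad b_r=\Tr\tilde XG_r^2,\qquad\phi_r=\Tr(\tilde X\Im G_r)^2=\eta_r^2\|G_r\tilde XG_r\|_2^2.
\]
We have $\|G_0\tilde X\|_2^2=\eta_0^{-1}\Tr\tilde X^2\Im G_0\le\eta_0^{-1}\Tr X^2\Im G_0\le\eta_0^{-2}$ and $\|G_r\|_2^2\lesssim N/\eta_r$. Hence $a_0=0$, $|b_0|^2\lesssim N\eta_0^{-3}$ and $\phi_0\le\eta_0^{-2}$. Stop the flow when $\phi_r$ reaches $\Phi^2$, where $\Phi=N^{\epsilon'}/\eta_0$.

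Up to this time, the quadratic variations of $a,b,\phi$ have rates at most $C\Phi^2/(N\eta_r^2)$, $C\Phi^2/(N\eta_r^4)$ and $C\Phi^4/(N\eta_r^2)$, respectively. The drift of $b$ is $\av{G_r^2}b_r+2\av{G_r-M}\Tr\tilde XG_r^3$. Here $|\Tr\tilde XG_r^3|\lesssim\Phi N^{1/2}\eta_r^{-3/2}$, and $\int_0^\tau|\av{G_r^2}|\dif r\lesssim1$ w.v.h.p.\ by the local law and Cauchy's formula. The drift of $a$ is $O_\prec(|b_r|/(N\eta_r))$. The Burkholder--Davis--Gundy and Gronwall inequalities give
\[
|b_r|\le C|b_0|+O_\prec(\Phi N^{-1/2}\eta_r^{-3/2}),\qquad a_r\prec\Phi(N\eta_r)^{-1/2}.
\]
The drift of $\phi$ is $\frac1{2N}(a_r^2\eta_r^{-2}-\Re b_r^2)+O_\prec(\phi_r/(N\eta_r^2))$. Thus
\[
\phi_r\le C\eta_0^{-2}+O_\prec\big(\Phi^2(N\eta_r)^{-1/2}\big)<\Phi^2,
\]
and w.v.h.p.\ the flow is never stopped. The lemma follows from $|\tilde X_{ii}|\,\Im(\lambda_i-z)^{-1}\le\phi_\tau^{1/2}$, rigidity, and $\eta_0\gtrsim\tau$.
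\end{proof}

\begin{proposition}[Relaxation]\label{prop:relax}
For a local statistic $F$ we have $\E[F\mid Y]-\E F\prec(N\tau t)^{-1}$.
\end{proposition}

\begin{proof}
Since $F$ is shift invariant, $\nabla F=\sum_{i\ne k}f_i(P_i-P_k)$. The coefficient $f_i=O(N)$ depends only on the eigenvalues and vanishes unless $N|\lambda_i-\lambda_k|\lesssim1$. For such $i$, exchanging $u_i$ and $u_k$ multiplies the density \eqref{eq:dens} by $e^{-\Delta_i}$, where by \eqref{eq:Y}
\[
\Delta_i=\frac N\tau(\lambda_i-\lambda_k)(Y_{ii}-Y_{kk})\prec(N\tau)^{-1/2}.
\]
The exchange reverses the signs of $P_i-P_k$ and of $\Delta_i$. Therefore
\[
\E[\nabla F\mid Y]=\sum_{i\ne k}\E\big[f_i\tanh(\Delta_i/2)(P_i-P_k)\mid Y\big].
\]
Test this identity against its normalized left-hand side and apply Lemma \ref{lem:HS}. We get
\begin{equation}\label{eq:grad}
\|\E[\nabla F\mid Y]\|_2\prec N(N\tau)^{-3/2}.
\end{equation}
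Now reveal the Gaussian component continuously, until the variance $\tau$ remains. The conditional expectation of $F$ is a martingale with quadratic variation $O_\prec(\int_\tau^tN(Nr)^{-3}\dif r)$. Hence $\E[F\mid Y]-\psi\prec(N\tau)^{-1}$, where $\psi=\E[F\mid W']$.

It remains to bound $\psi-\E\psi$. Let $\E_e$ average over a single entry $e$ of $W'$. By \eqref{eq:entry}, $\psi$ and its gradient in this entry agree, up to $O_\prec(N^{-C})$, with those of a Taylor polynomial of bounded degree. All norms on such polynomials are equivalent, and the entry law dominates $\vartheta\nu$ with $\vartheta\sim t$. Thus
\[
|\psi-\E_e\psi|^2\prec(Nt)^{-1}\E_e|\partial_e\psi|^2+N^{-C}.
\]
Reveal the entries one by one, with filtration $(\cF_e)$. The squared martingale differences of $\psi$ are then $O_\prec((Nt)^{-1}\E[|\partial_e\psi|^2\mid\cF_{e-1}]+N^{-C})$. Recall the dual Doob inequality $\|\sum_e\E[Z_e\mid\cF_{e-1}]\|_{L^r}\le r\|\sum_eZ_e\|_{L^r}$ for $Z_e\ge0$. Together with Burkholder's inequality and \eqref{eq:grad} at $\tau=t$, it gives $\psi-\E\psi\prec(Nt^2)^{-1}$.
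\end{proof}

\subsection{Conclusion}
Let $B^1,\dots,B^p$ be independent copies of $B=B_t$. For $\varrho\in[0,1]^p$ put
\[
H_l=D_l+\sqrt{1-t}\,W'+\varrho_lB+(1-\varrho_l^2)^{1/2}B^l,\qquad\phi(\varrho)=\E\prod_l\big(F_l(H_l)-\E F_l\big).
\]
Then $\Psi(t)=\phi(1,\dots,1)$. Put $n_l=1+\min_{l'\ne l}\Tr(D_l-D_{l'})^2$.

Condition on the Gaussian matrices and absorb them into the deformations. Their components along $D_l-D_{l'}$ are $O_\prec(N^{-1/2})$ in Hilbert--Schmidt norm. So \eqref{eq:theta} gives $\Tr\Theta_l\Theta_{l'}\prec1/n_l$ for the weights of $H_l$ and $H_{l'}$.

Let $(X_\alpha)$ be an orthonormal basis of the Hermitian matrices, and let $\partial^{(l)}$ act on $H_l$. Gaussian interpolation gives
\[
\partial_{\varrho_l}^J\phi=\E\Big(\frac tN\sum_{l'\ne l}\varrho_{l'}\sum_\alpha\partial^{(l)}_{X_\alpha}\partial^{(l')}_{X_\alpha}\Big)^J\prod_{j}\big(F_j(H_j)-\E F_j\big).
\]
Insert Lemma \ref{lem:struct} and use $\sum_\alpha X_\alpha\otimes X_\alpha=\sum_{a,b}e_ae_b^*\otimes e_be_a^*$. The result is a product of traces containing $2J$ factors $\mathcal G$ in total. Of any two cyclically adjacent factors, one belongs to $H_l$ and the other to some $H_{l'}$ with $l'\ne l$. In particular, every trace has at least two factors. Write $\mathcal G=N\Theta^{1/2}\mathcal K\Theta^{1/2}$ with $\|\mathcal K\|\le1$, and estimate each of the $2J$ junctions by $\|\Theta_l^{1/2}\Theta_{l'}^{1/2}\|_2$. This gives
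\[
\partial_{\varrho_l}^J\phi\prec(N/n_l)^J.
\]

For each $l$ in turn, apply \eqref{eq:extra} in the variable $1-\varrho_l$ with step $u_l=N^{-1-\epsilon}n_l$. Up to $O(N^{-C})$, this writes $\Psi(t)$ as a bounded combination of values $\phi(\varrho)$ with $1-\varrho_l\sim u_l$ for all $l$. At these values we condition on $W'$ and $B$, which makes the factors independent. The $l$th factor is averaged over a Gaussian component of variance $\tau\sim tu_l$. Its conditional mean is $O_\prec(N^{3\epsilon}/n_l)$, by Proposition \ref{prop:relax} if $\tau\ge1/N$ and trivially otherwise. Hence
\begin{equation}\label{eq:dect}
\Psi(t)\prec N^{3p\epsilon}\prod_ln_l^{-1}.
\end{equation}
Since $\epsilon$ is arbitrary, \eqref{eq:gft} proves Theorem \ref{thm:dec}. \qed

\section{The critical window: Proof of Part 1 of Theorem \ref{thm:wn}}\label{sec:loc}

In this section $W=\sqrt{1-t}\,W'+B_t$, where $W'$ is a Wigner matrix and $N^{-1/8}\le t\le N^{-\epsilon}$. Put $s=N^{-1/2}$, and let $\cF$ be generated by $W'$ and $B_{t-s}$. To compare different dimensions we take any integer $n\in[N,4N]$ and set
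\[
K=\lfloor n^\delta\rfloor,\qquad m=\lfloor n^{\delta^2}\rfloor,\qquad L=n^{\delta^3},\qquad h=L^{-1/4},
\]
where $\delta>0$ is a small absolute constant. The exponents $C$ in $L^C$ and $m^C$ below do not depend on $\delta$.

Choose a measurable oriented frame $(e_1,e_2)$ that is orthonormal for $\mathcal Q_x(\dif D,\dif D)$. Put $A_l=\partial_{e_l}D(x)$ and $\Omega_x=\omega(e_1,e_2)$, so that $\omega=\Omega\dA$. Let
\[
y(\xi)=\exp_x\big(N^{-1/2}(\xi_1e_1+\xi_2e_2)\big),\qquad\mathcal U_x=\{y(\xi):|\xi|\le L\},
\]
with the exponential map of the given metric. On $\mathcal U_x$ we have $\dif\mathcal A=N^{-1}(1+O(LN^{-1/2}))\dif\xi$.

We treat two fields at once. The first is the local statistic $F_x$, with $\bar F_x=F_x-\E F_x$. The second is the truncated curvature
\begin{equation}\label{eq:trunc}
F_x=\bar F_x=N^{-1}\chi_h\Omega_x,\qquad\chi_h=\chi(\rho_x\gap_x/h),
\end{equation}
where $\chi$ is smooth and monotone, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Almost everywhere $|\partial_X\gap_x|\lesssim\|X\|_x$. So Lemma \ref{lem:pert} and \eqref{eq:norms} show that in both cases
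\begin{equation}\label{eq:Fb}
F_x\prec L,\qquad|\nabla F_x|_x\prec NL.
\end{equation}

\subsection{The Gaussian model}
For Hermitian matrices $\Lambda_0,a_1,a_2$ of size $2m+1$ put $\mathsf H(\xi)=\Lambda_0+\xi_1a_1+\xi_2a_2$. Let $F^*(\xi)$ be the analogue of $F$ for the middle eigenvalue of $\mathsf H(\xi)$. That is, the differences $N\rho_x(\lambda_i-\lambda_k)$ are replaced by eigenvalue differences of $\mathsf H(\xi)$, and $\Omega/N$ by the density of its curvature with respect to $\dif\xi$.

In the \emph{Gaussian model}, $\Lambda_0$ is diagonal with entries $\frac n\pi(\mu_{\lfloor n/2\rfloor+j}-\mu_{\lfloor n/2\rfloor})$, $|j|\le m$, where $\mu$ is the spectrum of an $n\times n$ GUE matrix. The matrices $a_1,a_2$ are GUE with entries of unit variance, and all three are independent. In this model define
\begin{equation}\label{eq:sigman}
C_n(\xi)=\Cov(F^*(0),F^*(\xi)),\qquad\sigma_n^2=\int_{|\xi|\le L}C_n(\xi)\,\dif\xi\in\R.
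\end{equation}
For the curvature $\E F^*(0)=0$, since exchanging $a_1$ and $a_2$ reverses its sign.

\begin{proposition}[Universality in the critical window]\label{prop:loc}
Uniformly in $x$ and $|\xi|\le L$,
\begin{equation}\label{eq:loc}
\E[\bar F_x\bar F_{y(\xi)}\mid\cF]=C_n(\xi)+O_\prec(L^{-3}).
\end{equation}
Moreover,
\begin{equation}\label{eq:lln}
\mathcal V:=N\int_\Sigma\int_{\mathcal U_x}\varphi(x)\varphi(y)\bar F_x\bar F_y\dA(y)\dA(x)=\sigma_n^2\mathcal A_\varphi+O_\prec(L^{-1}).
\end{equation}
\end{proposition}

Fix $x$. Put $\Lambda=N\rho_x(H(x)-\lambda_k)$ and $\mathsf a_l=\sqrt N\rho_x\mathring A_l$. For $r\in\{m,K\}$ let $\Pi_r=\sum_{|i-k|\le r}P_i$. Let $\cF^r$ be generated by $\cF$, all eigenvalues of $H(x)$, and the $P_i$ with $|i-k|>r$.

\begin{lemma}\label{lem:haar}
W.v.h.p., the law of the frame $(u_i)_{|i-k|\le r}$ given $\cF^r$ has density $1+O(N^{-1/5})$ with respect to the Haar measure on frames of the range of $\Pi_r$.
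\end{lemma}

\begin{proof}
Use \eqref{eq:dens} with $\tau=s$. Up to a constant, the logarithm of the density is $\frac Ns\sum_{|i-k|\le r}(\lambda_i-\lambda_k)\mathring Y_{ii}$. By \eqref{eq:Y}, $\|\Pi_r\mathring Y\Pi_r\|\prec K\sqrt{s/N}$. So the oscillation of the logarithm over all frames, an $\cF^r$-measurable quantity, is $O_\prec(K^3N^{-1/4})$.
\end{proof}

By the Hanson--Wright inequality, every $\cF^r$-measurable operator $\Gamma$ on the range of $\Pi_r$ therefore satisfies
\begin{equation}\label{eq:HW}
\Gamma_{ij}=\delta_{ij}\frac{\Tr\Gamma}{2r+1}+O_\prec(\|\Gamma\|_2/r).
\end{equation}
The next lemma is proved in Section \ref{app:win}.

\begin{lemma}\label{lem:win}
For $L\le R\le K$ and $w=R+|\Lambda|$ we have $\|w^{-1/2}\mathsf a_lw^{-1/2}\|\prec R^{-1/8}$. The matrices $\hat a_l=\Pi_K\mathsf a_l\Pi_K$ satisfy
\[
\|\hat a_l\|+|\Tr\hat a_l|\prec K^{7/8},\qquad\Tr\hat a_l\hat a_{l'}=4K^2\big(\delta_{ll'}+O_\prec(K^{-1/8})\big).
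\]
\end{lemma}

\subsection{Reduction to finitely many levels}

\begin{lemma}\label{lem:eff}
Let $\Pi=\Pi_m$, and evaluate $F^*$ at $\Lambda_0=\Pi\Lambda\Pi$ and $a_l=\Pi\mathsf a_l\Pi$. Then $F_{y(\xi)}-F^*(\xi)\prec L^Cm^{-1/18}$ for $|\xi|\le L$.
\end{lemma}

\begin{proof}
All statements in this proof hold w.v.h.p. Let $|\xi|\le2L$, $R=L^{16}$ and $w=R+|\Lambda|$. Up to a scalar, $N\rho_xH(y(\xi))$ equals $\mathcal H=\Lambda+V$, where $V=\xi\cdot\mathsf a+V_2$ is deterministic and $\|V_2\|\lesssim L^2$. By Lemma \ref{lem:win} and \eqref{eq:norms},
\begin{equation}\label{eq:form}
\|w^{-1/2}Vw^{-1/2}\|\le\tfrac14,\qquad\|w^{-1/2}Vw^{-1/2}\|_2\prec L,
\end{equation}
and the same holds for $\xi\cdot\mathsf a$ in place of $V$.

\emph{Step 1: Schur complement.} Let $\Pi'=1-\Pi$ and let $E$ be real with $|E|\le R$. On the range of $\Pi'$ we have $|\Lambda|\ge m/2$. By \eqref{eq:form}, the block $\Pi'(\mathcal H-E)\Pi'$ has $k-m-1$ negative eigenvalues, and its inverse $T(E)$ satisfies $\|w^{1/2}T(E)w^{1/2}\|\le2$. The Schur complement of this block is
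\[
\mathsf H(\xi)-E+\Gamma(E),\qquad\Gamma(E)=\Pi\big(V_2-VT(E)V\big)\Pi.
\]
The operator $\Gamma(0)$ is $\cF^m$-measurable. Put $\tilde V=(m+|\Lambda|)^{-1/2}V(m+|\Lambda|)^{-1/2}$. By Lemma \ref{lem:win},
\[
\|\Gamma(0)\|_1\lesssim mL^2+m\|\tilde V\|_2^2\prec mL^2,\qquad\|\Gamma(0)\|_2\lesssim\sqrt mL^2+m\|\tilde V\|\|\tilde V\|_2\prec L^2m^{7/8}.
\]
So \eqref{eq:HW} gives a real scalar $\varsigma\prec L^2$ such that all entries of $\Gamma(0)-\varsigma$ are $O_\prec(L^2m^{-1/8})$. Also $\Tr w^{-1}\prec1$, and $T(E)-T(0)=ET(E)T(0)$ gives $\|w^{1/2}(T(E)-T(0))w^{1/2}\|\lesssim R/m$. Hence the Schur complement equals
\[
\mathsf H'+\mathcal E,\qquad\mathsf H'=\mathsf H(\xi)+\varsigma-E,\qquad\pm\mathcal E\le m^{-1/9}w.
\]

\emph{Step 2: Eigenvalues.} For $\eta\ge R$, \eqref{eq:form} and a Neumann series give $\Im(\mathsf H-\ii\eta)^{-1}\lesssim w^{-1}$ on the range of $\Pi$. Since $\|\mathsf H\|\lesssim m$, summation over dyadic $\eta\in[R,m]$ yields $(R+|\mathsf H|)^{-1}\lesssim w^{-1}\log N$. Inversion is operator monotone, so
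\begin{equation}\label{eq:wH}
w\le R^2(1+|\mathsf H'|),\qquad\pm\mathcal E\le\varepsilon(1+|\mathsf H'|),\qquad\varepsilon:=R^2m^{-1/9}.
\end{equation}
Let $\nu_{-m}\le\dots\le\nu_m$ be the eigenvalues of $\mathsf H(\xi)$. By \eqref{eq:form} and the min-max principle, $|\nu_j|\le R/2$ for $|j|\le L$. Inertia is additive under Schur complements. So, by \eqref{eq:wH}, the number of negative eigenvalues of $\mathcal H-E$, reduced by $k-m-1$, lies between the numbers of eigenvalues of $\mathsf H'$ below $-2\varepsilon$ and below $2\varepsilon$. Thus
\[
|\lambda_{k+j}(\mathcal H)-\varsigma-\nu_j|\le3\varepsilon,\qquad|j|\le L.
\]
Together with rigidity at $y(\xi)$ and the Lipschitz continuity of $\rho_y$, this proves the lemma for local statistics. It also shows that the two cutoffs in the curvature differ by $O(\varepsilon/h)$.

\emph{Step 3: Eigenvectors.} Assume that the gaps at $\nu_0$ are at least $h/4$. Let $\psi$ be the $k$th eigenvector of $\mathcal H$, with eigenvalue $E$, and let $\phi=\Pi\psi$. Then $\mathsf H'\phi=-\mathcal E\phi$ and $\Pi'\psi=-T(E)V\phi$. If $P^*$ denotes the eigenprojection of $\nu_0$, then \eqref{eq:wH} gives
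\[
\|(1+|\mathsf H'|)^{1/2}(1-P^*)\phi\|\lesssim\varepsilon h^{-1}\|(1+|\mathsf H'|)^{1/2}\phi\|.
\]
It follows that the norm on the right is $O(1)$, and that $\|\Pi'\psi\|\lesssim m^{-1/2}\|w^{1/2}\phi\|\lesssim Rm^{-1/2}$. Therefore
\[
\|P(y(\xi))-P^*(\xi)\|\le L^Cm^{-1/9}.
\]
Suppose now that $|\xi|\le L$ and one of the cutoffs is nonzero, so that the gaps at $\nu_0$ are at least $h/2$. Shift either coordinate of $\xi$ by $m^{-1/18}$. Lemma \ref{lem:pert} applies to $H(y(\xi))$ by \eqref{eq:norms}, and to $\mathsf H(\xi)/N$ by \eqref{eq:wH}. It shows that the gap assumption persists, and that the difference quotients of $P$ and $P^*$ approximate their $\xi$-derivatives up to $L^Cm^{-1/18}$. These derivatives are $O(L^C)$. The last display, applied at both points, shows that they agree up to $L^Cm^{-1/18}$. The same then holds for the curvatures.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loc}}
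If $\|a_l\|\le m^2$, which holds w.v.h.p.\ in both models, then $F^*(\xi)$ is bounded and Lipschitz in $(\Lambda_0,a_1,a_2)$ with constants $m^C$. By Lemma \ref{lem:eff}, \eqref{eq:loc} will follow once we show that, given $\cF$, the law of $(\Lambda_0,a_1,a_2)$ is w.v.h.p.\ within Wasserstein distance $m^CK^{-1/9}$ of the Gaussian model.

\emph{Eigenvectors.} Condition on $\cF^K$. By Lemma \ref{lem:haar} we may represent the central $2m+1$ eigenvectors as the columns of $Z(Z^*Z)^{-1/2}$, where $Z$ is a standard complex Gaussian $(2K+1)\times(2m+1)$ matrix. Then
\[
a_l=Z^*\hat a_lZ/(2K+1)+O_\prec(m^2K^{-1/2}).
\]
Let $Q_\alpha$ be the real orthonormal coordinates of the two main terms. They are quadratic forms in Gaussian variables. By Lemma \ref{lem:win}, their means are $O_\prec(K^{-1/8})$, their covariances are $\delta_{\alpha\beta}+O_\prec(K^{-1/8})$, and
\[
\Var(\nabla Q_\alpha\cdot\nabla Q_\beta)\lesssim K^{-4}\max_l\|\hat a_l\|^2\max_l\|\hat a_l\|_2^2\prec K^{-1/4}.
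\]
By \cite[Theorem 3.5]{NPR}, the squared Wasserstein distance between $Q-\E Q$ and a standard Gaussian vector is at most $\sum_{\alpha,\beta}\E(\delta_{\alpha\beta}-\frac12\nabla Q_\alpha\cdot\nabla Q_\beta)^2$. This is $O_\prec(m^4K^{-1/4})$. Since $\Lambda_0$ is $\cF^K$-measurable, it remains to identify its law.

\emph{Eigenvalues.} We use \cite[Theorem 3.1]{LSY} in the complex case, in the form obtained by subtracting its conclusions for two indices. There is $c_0>0$ with the following property. Let $V$ be a deterministic Hermitian $n\times n$ matrix with $\|V\|\le n^{10}$. Assume that $n^{-1}\Im\Tr(V-z)^{-1}\sim1$ for $|\Re z-\lambda_k(V)|\le n^{-1/10}$ and $n^{-3/4}\le\Im z\le10$. Let $\lambda$ be the spectrum of $V+\sqrt{s'}\,\mathrm{GUE}$, where $s'\sim n^{-1/2}$. Then $\lambda$ can be coupled with $\mu$ so that, for a deterministic $b\sim1$, w.v.h.p.
\[
\max_{|j|\le n^{c_0}}\big|b(\lambda_{k+j}-\lambda_k)-(\mu_{\lfloor n/2\rfloor+j}-\mu_{\lfloor n/2\rfloor})\big|\le n^{-1-c_0}.
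\]
We apply this given $\cF$, with $s'=sn/N$ and
\[
V=\big(D(x)+\sqrt{1-t}\,W'+B_{t-s}\big)\oplus n^{10}I_{n-N}.
\]
The hypothesis holds by the local law. The upper left block of $V+\sqrt{s'}\,\mathrm{GUE}$ is $H(x)$, and its eigenvalues differ from $\lambda_1,\dots,\lambda_N$ by $O(n^{-10})$. Rigidity at $j=\lfloor n^{c_0}\rfloor$ forces $bn/\pi=N\rho_x(1+O_\prec(n^{-c_0}))$. Hence $\Lambda_0$ is coupled to its Gaussian counterpart up to $O_\prec(mn^{-c_0})$. This proves \eqref{eq:loc}.

\emph{Concentration.} Since $\varphi$ has bounded variation, $N\int\!\int_{\mathcal U_x}|\varphi(x)-\varphi(y)|\lesssim L^3N^{-1/2}$. So \eqref{eq:loc} gives $\E[\mathcal V\mid\cF]=\sigma_n^2\mathcal A_\varphi+O_\prec(L^{-1})$. Next, $\nabla\mathcal V=\int\beta_y\nabla F_y\dA(y)$ with $\beta_y\prec L^3$. By \eqref{eq:cross} and \eqref{eq:Fb},
\begin{equation}\label{eq:poin}
\|\nabla\mathcal V\|_2^2\prec L^8N^2\iint\theta_{yy'}\prec L^8N.
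\end{equation}
Given $\cF$, the remaining Gaussian coordinates have variance $s/N$. The Gaussian Poincar\'e inequality for high moments gives $\mathcal V-\E[\mathcal V\mid\cF]\prec L^4\sqrt s$, which proves \eqref{eq:lln}. \qed

\subsection{Proof of Part 1}\label{sec:part1}
Let $S=\sqrt N\int\varphi\bar F\dA$ and fix $p\ge2$. By \eqref{eq:gft}, it suffices to compute $\E S^p$ for $W^{(t)}$ with $t\sim N^{-\epsilon}$ and $\epsilon\ll\delta^3/p$. Write the moment as an integral over $x_1,\dots,x_p$, and join each point to its nearest neighbour, at distance $d_l$. By \eqref{eq:dect}, the integrand is at most $N^{p/2+4p\epsilon}\prod_l(1+Nd_l^2)^{-1}$.

Almost everywhere, each component of this graph consists of one mutual pair with trees attached. Integrate from the leaves. Each vertex outside the mutual pairs contributes $O(N^{-1}\log N)$. Each mutual pair contributes $O(N^{-1})$, and only $O(N^{-1}L^{-2})$ if its second point lies outside the neighbourhood $\mathcal U$ of its first point.

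Call a configuration good if it splits into pairs $(x,y)$ with $y\in\mathcal U_x$, and different pairs are at distance at least $L^2N^{-1/2}$. By the preceding bounds, the other configurations contribute $O(N^{5p\epsilon}L^{-2})$ in absolute value. A good configuration determines its pairing. Hence $\E S^p=O(L^{-1})$ for odd $p$. For even $p$, \eqref{eq:lln} gives
\[
\E S^p=(p-1)!!\,\E\mathcal V^{p/2}+O(L^{-1})=(p-1)!!\,\big(\sigma_n^2\mathcal A_\varphi+O(L^{-1/2})\big)^{p/2}+O(L^{-1}).
\]

Take $p=2$ and $\varphi=1$ for a family from Example \ref{ex}. The left-hand side does not depend on $n$, so $|\sigma_n^2-\sigma_{n'}^2|\lesssim N^{-\delta^3/2}$ for $n,n'\in[N,4N]$. Summation over dyadic $N$ shows that $\sigma_n^2$ has a limit $\sigma_F^2\ge0$, and that
\begin{equation}\label{eq:rate}
|\sigma_n^2-\sigma_F^2|\lesssim n^{-\delta^3/2}.
\end{equation}
This proves the convergence of moments.

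For positivity, let $W$ be GUE and take $f(y)=y-x$ on the unit sphere in Example \ref{ex}. Up to $O_\prec(L^CN^{-1/2})$, the variable $F_{y(\xi)}$ equals $F(\sqrt{1-u^2}\,W+uU)$. Here $u=|\xi|/(\rho_x\sqrt N)$ and $U$ is an independent GUE matrix. The Ornstein--Uhlenbeck semigroup is positive definite. So averaging \eqref{eq:loc} over the deformation gives $C_n(\xi)\ge-L^{-5/2}$. By \eqref{eq:norms}, $F_{y(\xi)}-F_x\prec|\xi|$, and hence $C_n(\xi)=C_n(0)+o(1)$ for $|\xi|\le n^{-\epsilon}$. If $\Var F_x\not\to0$, then $C_n(0)\gtrsim1$ along a subsequence. Along it $\sigma_n^2\gtrsim n^{-2\epsilon}$ for every small $\epsilon$, and \eqref{eq:rate} forces $\sigma_F>0$. \qed

\section{Curvature as a divergence: Proof of Part 2 of Theorem \ref{thm:wn}}

Until Section \ref{sec:end} we assume that $W=\sqrt{1-t}\,W'+B_t$ with $t=N^{-\delta^4}$. We write $Y=H(x)-B_t$, and $F_x$ denotes the truncated curvature \eqref{eq:trunc}.

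\subsection{The vector field}

\begin{lemma}\label{lem:div}
On the set of Hermitian matrices for which $\lambda_k$ is simple, the vector field
\[
v^0_x=\frac\ii{2\pi}\Tr(P\mathring A_2)\,[P,\partial_{A_1}P]
\]
satisfies $\dv v^0_x=\Omega_x$. Its diagonal in the eigenbasis vanishes.
\end{lemma}

\begin{proof}
Let $X_A=\ii[P,\partial_AP]$. This matrix is Hermitian and has vanishing diagonal in the eigenbasis. We claim that $\dv X_A=0$. By unitary covariance we may evaluate at a diagonal $H$. The map $A\mapsto\dv X_A(H)$ is linear and invariant under conjugation by diagonal unitaries, so we may take $A$ real and diagonal. Then $X_A(\overline{H'})=-\overline{X_A(H')}$ for $H'$ near $H$. Complex conjugation is a linear isometry that fixes $H$. So the divergence at $H$ equals its own negative.

The Hessian of $\lambda_k$ is symmetric, which means $\partial_X\Tr(P\mathring A_2)=\Tr(X\partial_{A_2}P)$. Therefore
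\[
2\pi\dv v^0_x=\Tr(X_{A_1}\partial_{A_2}P)=\ii\Tr P[\partial_{A_1}P,\partial_{A_2}P]=2\pi\Omega_x.\qedhere
\]
\end{proof}

Thus $v^0_x$ does not move the eigenvalues, and multiplication by a function of $\gap$ commutes with taking its divergence. Moreover, $\Tr v_x^0=\Tr Hv_x^0=0$.

We condition on $W'$ and regard everything as a function of $B_t$. The Gaussian divergence $\Div v=\dv v-\frac Nt\Tr(B_tv)$ satisfies
\begin{equation}\label{eq:ibp}
\E[\Phi\Div v]=-\E\,\partial_v\Phi,\qquad\partial_v\Div v'=\Div(\partial_vv')-\mathcal B(v,v'),
\end{equation}
where
\[
\mathcal B(v,v')=\frac Nt\Tr(vv')+\operatorname{tr}(\nabla v\circ\nabla v').
\]
Here $\operatorname{tr}$ is the trace of a linear map on the Hermitian matrices. In particular, $\E(\Div v)^2=\E\mathcal B(v,v)$. Our fields and their divergences will be bounded and Lipschitz. For such fields the second identity in \eqref{eq:ibp} holds when tested against Lipschitz functions, as one sees by mollifying $v'$.

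Let $h_0=N^{-C_0}$ with $C_0$ large, and let $v_x$ be either $\chi_hv^0_x$ or $(\chi_{h_0}-\chi_h)v_x^0$. Let $\zeta_x$ equal $\gap_x^{-2}$ on the support of the cutoff and zero elsewhere. By Lemma \ref{lem:pert} and \eqref{eq:norms}, simultaneously for all $X$,
\begin{equation}\label{eq:v}
|v_x|_x\prec\zeta_x^{1/2},\qquad|\partial_Xv_x|_x\prec\zeta_x\|X\|_x.
\end{equation}
With $\mathcal T_xX=\Theta_x^{1/2}X\Theta_x^{1/2}$, the second bound says that $\nabla v_x=N\mathcal T_x\mathcal K_x\mathcal T_x$ with $\|\mathcal K_x\|\prec\zeta_x$. The Hilbert--Schmidt norm of $\mathcal T_x\mathcal T_y$ is $\theta_{xy}$. Using also \eqref{eq:cross} and \eqref{eq:theta}, we obtain the summable bound
\begin{equation}\label{eq:B}
\mathcal B(v_x,v_y)\prec\Big(\frac Nt\theta_{xy}+N^2\theta_{xy}^2\Big)\zeta_x\zeta_y\prec\frac{N^2\zeta_x\zeta_y}{t\,(1+Nd(x,y)^2)^2}.
\end{equation}
Finally, \eqref{eq:norms} gives
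\begin{equation}\label{eq:R}
\Div v_x=\dv v_x+\mathcal R_x,\qquad\mathcal R_x=\frac Nt\Tr(\mathring Yv_x)\prec\frac{\sqrt{N\zeta_x}}t.
\end{equation}

\subsection{Stein's method}
In this subsection $v_x=\chi_hv^0_x$, so that $\zeta_x\le L^{1/2}$. Put
\[
Z_x=\Div v_x=NF_x+\mathcal R_x,\qquad S=N^{-1/2}\int\varphi Z\dA.
\]

\begin{lemma}\label{lem:stein}
If $|f'|,|f''|\le1$, then $\E Sf(S)=\sigma_n^2\mathcal A_\varphi\E f'(S)+O(L^{-1/2})$.
\end{lemma}

\begin{proof}
Let $S^x$ be the part of $S$ that comes from $\Sigma\setminus\mathcal U_x$. We have $Z_x\prec NL$ and $S-S^x\prec L^3N^{-1/2}$. Taylor's formula and \eqref{eq:R} give
\[
N^{-1/2}\int\varphi(x)\,\E\big[Z_x(f(S)-f(S^x))\big]\dA(x)=\E[f'(S)\mathcal V]+O(L^CN^{-1/2}).
\]
By \eqref{eq:lln}, this is the main term. For the rest we integrate by parts twice using \eqref{eq:ibp}. With $X_{xy}=\partial_{v_x}v_y$,
\[
\E[Z_xf(S^x)]=N^{-1/2}\int_{\Sigma\setminus\mathcal U_x}\varphi(y)\,\E\big[f'(S^x)\mathcal B(v_x,v_y)+f''(S^x)\partial_{X_{xy}}S^x\big]\dA(y).
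\]
Multiply by $N^{-1/2}\varphi(x)$ and integrate over $x$. By \eqref{eq:B}, the first term contributes $O_\prec(t^{-1}L\cdot L^{-2})$. For the second, \eqref{eq:v} and \eqref{eq:cross} give $|X_{xy}|_y\prec LN\theta_{xy}$. Since $\partial_XZ_z\prec NL\|X\|_z$,
\[
\partial_{X_{xy}}S^x\prec N^{-1/2}\int N^2L\,\theta_{yz}|X_{xy}|_y\dA(z)\prec N^{3/2}L^2\theta_{xy}.
\]
So the second term contributes $O_\prec(L^2N^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:R}
We have $N^{-1/2}\int\varphi\mathcal R\dA\prec L^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:v}, $|\nabla\mathcal R_x|_x\prec N^{3/2}L$. As in \eqref{eq:poin}, the expression in the lemma is therefore within $O_\prec(L\sqrt s)$ of its expectation given $\cF$. It remains to bound $N^{-1/2}\E[\mathcal R_x\mid\cF^K]$ for fixed $x$.

Let $u=u_k$ and $G^\circ=\sum_{j\ne k}P_j/(\lambda_j-\lambda_k)$. Since $\partial_AP=-PAG^\circ-G^\circ AP$,
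\[
N^{-1/2}\mathcal R_x=-\frac{\chi_h}{\pi t\rho_x}\av{u,\hat a_2u}\,\Im\av{u,\mathring YG^\circ\mathring A_1u}.
\]
By Lemma \ref{lem:haar}, we may take the frame in $\Pi=\Pi_K$ to be Haar distributed, at the cost $O_\prec(LN^{-1/5})$. Averaging over the frame with $u$ fixed replaces $G^\circ\Pi$ by $\beta(\Pi-P)$. Here $\beta\prec N/(Kh)$ is the mean of $(\lambda_j-\lambda_k)^{-1}$ over $0<|j-k|\le K$. The term $\beta P$ does not contribute to the imaginary part. So the last factor becomes $\av{u,\Gamma u}$, where
\[
\Gamma=\Im\big[\Pi\mathring Y\big(G^\circ(1-\Pi)+\beta\Pi\big)\mathring A_1\Pi\big].
\]
This matrix does not depend on the scalar subtracted from $Y$, so it is $\cF^K$-measurable. We have $|G^\circ(1-\Pi)+\beta\Pi|\prec N\Theta/h$ and $\Pi\lesssim K\Theta$. Thus \eqref{eq:norms} gives $\|\Gamma\|_1\prec K/h$. By Lemma \ref{lem:win}, the average over $u$ is
\[
\E\av{u,\hat a_2u}\av{u,\Gamma u}=\frac{\Tr\hat a_2\Tr\Gamma+\Tr\hat a_2\Gamma}{(2K+1)(2K+2)}\prec\frac{K^{-1/8}}h.\qedhere
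\]
\end{proof}

\subsection{Small gaps}
For $j\in\{k-1,k\}$ let $\ell_j=N(\lambda_{j+1}-\lambda_j)$. The following estimates are proved in Section \ref{app:rep}.

\begin{lemma}\label{lem:rep}
For any $\epsilon,C>0$ and $u\ge N^{-C}$ we have $\PP(\ell_j\le u)\lesssim N^\epsilon(u/t)^3$. Moreover, $\E\gap^{-5/2}\le N^{C_1}$ for a constant $C_1$, uniformly over all deformations. The latter bound also holds for the matrices $W$ in Part 2 of Theorem \ref{thm:wn}.
\end{lemma}

Level repulsion alone is not enough, since $\gap^{-2}$ has no second moment. We also need to know that a gap cannot stay small on a large set.

In a chart put $z_l=\sqrt N(\partial_lH)_{ii'}$ and $\mathsf Z_{ii'}=(\Re z_l\bar z_{l'})_{l,l'=1,2}$. This matrix is nonnegative. Its trace is $T_{ii'}=|z_1|^2+|z_2|^2$ and its determinant is $J_{ii'}^2$, where $J_{ii'}=\Im z_1\bar z_2$. For $\Phi=\sum_{i\le j}f(\lambda_i)$, second order perturbation theory gives the Hessian in the parameter:
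\begin{equation}\label{eq:hess}
\Phi''=\sum_{i\le j}f'(\lambda_i)(D'')_{ii}+\sum_{i,i'\le j}\frac{f'(\lambda_i)-f'(\lambda_{i'})}{N(\lambda_i-\lambda_{i'})}\mathsf Z_{ii'}-2\sum_{i\le j<i'}\frac{f'(\lambda_i)\,\mathsf Z_{ii'}}{N(\lambda_{i'}-\lambda_i)}.
\end{equation}
For $i=i'$ the difference quotient is read as $f''(\lambda_i)$. For a smooth strictly convex function $\Psi$ on a disc $Q$, the area formula and the divergence theorem give
\begin{equation}\label{eq:MA}
\int_Q\det\Psi''\le\pi\sup_Q|\Psi'|^2,\qquad\int_Q\Delta\Psi\le|\partial Q|\sup_Q|\Psi'|.
\end{equation}

First take $f(\lambda)=\lambda$ and $\Psi=CN(1+\|D\|_{C^2})|y|^2-\Phi$. Then \eqref{eq:MA} bounds $\int J_{ki}^2/(\lambda_i-\lambda_k)^2$ by $N^C(1+\|D\|_{C^2})^2$ for every $i\ne k$. The density of $|\omega|$ is at most $\sum_{i\ne k}|J_{ki}|/(\lambda_i-\lambda_k)^2$. By Cauchy--Schwarz, for every Borel set $E\subset\Sigma$,
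\begin{equation}\label{eq:crude}
\int_E|\omega|\le N^C(1+\|D\|_{C^2})\Big(\int_E\gap_y^{-2}\dif y\Big)^{1/2}.
\end{equation}
By Lemma \ref{lem:rep}, for any smooth family $D$,
\begin{equation}\label{eq:52}
\E|X_\varphi|^{5/2}\le N^C(1+\|D\|_{C^2})^{5/2}.
\end{equation}

\begin{lemma}\label{lem:sing}
We have $\E\big(N^{-1/2}\int\varphi(1-\chi_h)\,\omega\big)^2\lesssim h^{1/5}$.
\end{lemma}

\begin{proof}
By \eqref{eq:crude} and Lemma \ref{lem:rep}, the part with the cutoff $1-\chi_{h_0}$ has second moment at most $N^Ch_0^{1/2}$. This is at most $N^{-1}$ if $C_0$ is large. For the rest we use $v_x=(\chi_{h_0}-\chi_h)v_x^0$. The remainder in \eqref{eq:R} contributes $O_\prec(t^{-2}\sup_x\E\zeta_x)=O_\prec(t^{-5}h)$. Cover $\Sigma$ with bounded overlap by $O(N)$ coordinate discs $Q$ of radius $N^{-1/2}$. The kernel in \eqref{eq:B} is summable over the discs, so
\[
\frac1N\E\Big(\int\varphi\Div v\dA\Big)^2\prec\frac1t\max_Q\E\Big(N\int_Q\zeta_y\,\dif y\Big)^2+\frac1N.
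\]
Let $\mathbf 1_y$ be the indicator of $h_0\le\ell_j(y)\le2h/\kappa$. It suffices to prove, for $j\in\{k-1,k\}$,
\begin{equation}\label{eq:cell}
\E\Big(N\int_Q\mathbf 1_y\ell_j^{-2}\dif y\Big)^2\prec t^{-3}h^{1/4}.
\end{equation}

Let $x$ be the centre of $Q$. Subtract from $H(y)$ an affine scalar function of $y$, chosen so that at $x$ the quantile $\gamma_k$ vanishes and $\partial_lH=\mathring A$ with $A=\partial_lD$. By Proposition \ref{prop:known}(a) and \eqref{eq:norms}, we then have $\lambda_j(y)\prec N^{-1}$ and $\|\partial_lH(y)\|_y\prec\sqrt N$. These bounds and rigidity hold simultaneously on $Q$, because the quantities involved are Lipschitz in $y$ with polynomial constants.

Let $\eta=N^{-1+\epsilon}$. Choose $f$ with $f'=0$ below $-2\eta$, $f'=1$ above $-\eta$, and $0\le f''\le2/\eta$. The coefficients in the second sum of \eqref{eq:hess} are at most $N^{C\epsilon}\Theta_{ii}\Theta_{i'i'}$. So the first two sums are $O(N^{C\epsilon})$, and similarly $|\Phi'|\le N^{C\epsilon-1/2}$. Hence $\Psi=N^{C'\epsilon}|y-x|^2-\Phi$ is strictly convex with $\Psi''\ge\mathsf Z_{j,j+1}/\ell_j$. Writing $J=J_{j,j+1}$ and $T=T_{j,j+1}$, we obtain from \eqref{eq:MA}
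\[
N\int_QJ^2\ell_j^{-2}\prec1,\qquad N\int_QT\ell_j^{-1}\prec1.
\]
H\"older's inequality with exponents $8$, $8/3$ and $2$ now gives, for any Borel set $E\subset Q$,
\begin{equation}\label{eq:holder}
\Big(N\int_E\ell_j^{-2}\Big)^2\prec N\int_E\ell_j^{-11/4}|J|^{-1/2}T^{-3/4}.
\end{equation}

Fix $y$ and use the notation of Section \ref{sec:loc} with base point $y$. Up to bounded factors, we may compute $J$ and $T$ from $z_l=\av{u_j,\hat a_lu_{j+1}}$. By \eqref{eq:HW} and Lemma \ref{lem:win}, the Gram matrix of the two vectors $(1-P_j)\hat a_lu_j$ is $2K(I+O_\prec(K^{-1/8}))$. Let $\mathcal O_y$ be the event that it lies between $KI$ and $3KI$ and that the conclusion of Lemma \ref{lem:haar} holds. Condition on $\cF^K$ and $u_j$. On $\mathcal O_y$, the law of $u_{j+1}$ is at most twice the uniform law on a sphere in $\C^{2K}$. So $(z_1,z_2)$ has density at most $Ce^{-c|z|^2}$ on $\C^2$. The function $|\Im z_1\bar z_2|^{-1/2}|z|^{-3/2}$ is locally integrable, and therefore
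\[
\E\big[\mathbf 1_{\mathcal O_y}|J|^{-1/2}T^{-3/4}\mid\cF^K\big]\lesssim1.
\]
The event $\mathcal O_y$ holds w.v.h.p., and the integrand in \eqref{eq:cell} is polynomially bounded. So we may insert $\mathbf 1_{\mathcal O_y}$ there. By Lemma \ref{lem:rep}, $\E\mathbf 1_y\ell_j^{-11/4}\prec t^{-3}h^{1/4}$. Now \eqref{eq:holder} gives \eqref{eq:cell}.
\end{proof}

\subsection{Conclusion}\label{sec:end}
Lemmas \ref{lem:R} and \ref{lem:sing} give $\E(X_\varphi-S)^2\le N^{-c}$. Lemma \ref{lem:stein} with $f(S)=S$ gives $\E S^2=\sigma_n^2\mathcal A_\varphi+O(L^{-1/2})$. For this choice of $f$ we can also bound $\E S^2$ directly: the proof of Lemma \ref{lem:sing}, with gaps of order one allowed, gives $\E S^2\prec t^{-4}$. Since $t^{-4}h^{1/5}\le N^{-c}$, we obtain, with a smaller $c$,
\[
|\E X_\varphi^2-\sigma_n^2\mathcal A_\varphi|\le N^{-c}\qquad\text{for all }n\in[N,4N].
\]
As in Section \ref{sec:part1}, it follows that $\sigma_n^2$ converges at a polynomial rate to a limit $\sigma^2\ge0$. We prove $\sigma>0$ in Section \ref{app:pos}.

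For $\varphi\ne0$ and a $1$-Lipschitz test function, the solution of the Stein equation for $\mathcal N(0,\sigma^2\mathcal A_\varphi)$ has bounded first and second derivatives. So Lemma \ref{lem:stein} proves \eqref{eq:wn} for matrices with a Gaussian component of variance $t$.

We remove this component by the reverse heat flow of \cite{EPRSY}. Let $p$ be one of the entry densities. Let $\mathcal L$ be the Fokker--Planck operator of the Ornstein--Uhlenbeck process, and let $u\sim t$ be the time at which it has produced a Gaussian component of variance $t$. Fix $J$. Cut $p$ off smoothly at $|x|\sim t^{-\alpha}$, with $\alpha=\alpha(J)>0$ small. Restore the moments of order at most two by adding a smooth function supported in the unit ball. This function is smaller than any power of $t$. Call the result $\tilde p$, and put
\[
p'=p+\sum_{j=1}^J\frac{(-u\mathcal L)^j}{j!}\tilde p.
\]
Our assumption on $p$ gives $p/2\le p'\le2p$. The moments of $\tilde p$ of order at most two are the Gaussian ones, so the added terms do not change these moments. By Taylor's formula and $L^1$ contractivity, $\|e^{u\mathcal L}p'-p\|_{L^1}\lesssim t^{J+1}$.

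Let $W'$ have the entry densities $p'$. Then the laws of $W$ and $\sqrt{1-t}\,W'+B_t$ are within $O(N^2t^{J+1})$ in total variation. The bound \eqref{eq:52} holds for both, with an exponent independent of $J$. Taking $J$ large transfers \eqref{eq:wn} to $W$. \qed

\appendix
\section{Proofs of additional technical results}

\subsection{The metric and the proof of Lemma \ref{lem:win}}\label{app:win}
We first show that $\mathcal Q_x(A,A)\gtrsim\av{A^2}$ for traceless $A$; compare \cite[Theorem 2.9]{equi}. Let $T=\Im M$ and $Z=T^{1/2}\mathring AT^{1/2}$, so that $\av Z=0$. From $\Re M^2=T/\av T-2T^2$ we get $\Re\av{M^2\mathring A}=-2\av{TZ}$ and $\Re(1-\av{M^2})=2\av{T^2}$. For complex numbers with $\Re\beta>0$ one has $\Re(\alpha^2/\beta)\le(\Re\alpha)^2/\Re\beta$. Hence
\[
\pi^2\mathcal Q_x(A,A)\ge\av{Z^2}-\frac{\av{(T-\av T)Z}^2}{\av{T^2}}\ge\frac{\av T^2}{\av{T^2}}\av{Z^2}\gtrsim\av{A^2}.
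\]
The upper bound is immediate.

Now let $A=\mathring A_l$. Run \eqref{eq:flow} with $\tau=t$, for terminal points with $|\Re z-\gamma_k|\lesssim K/N$ and $L/N\le|\Im z|\le1$. Proposition \ref{prop:known}(a),(b), applied to $Y+B_r$, gives $A_{ij}\prec N^{-1/2}+\delta_{ij}|\lambda_i-z_r|$ for near $i,j$ in the eigenbasis of that matrix. Let $\eta_r$ be the smallest imaginary part involved. For two such resolvents we obtain
\begin{equation}\label{eq:two}
\||G_r|^{1/2}A|G_r'|^{1/2}\|_2\prec\sqrt N,\qquad\av{G_rAG_r'}\prec1+\frac1{\sqrt N\eta_r}.
\end{equation}
Consequently, a normalized trace with $q\ge2$ copies of $A$, separated by a total of $q+q'$ resolvents, is $O_\prec(N^{q/2-1}\eta_r^{-q'})$.

Consider $\av{G_1AG_2AG_3AG_4A}$ along the flow. It is initially $O(t^{-4})=O(\sqrt N)$. The It\^o terms split it into two traces, with $(1,3)$ or $(2,2)$ copies of $A$ and one extra resolvent each. Including the terms with $\av{G-M}$, the drift is $O_\prec(\sqrt N\eta_r^{-1}+\eta_r^{-2})$. The rate of the quadratic variation is $N^{-2}$ times traces with $q=8$ and $q'=2$, so it is $O_\prec(N\eta_r^{-2})$. The terminal value is therefore $O_\prec(\sqrt{N/\eta_t})$. For $\eta,\eta'\in[R/N,1]$ this gives
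\[
\|(\Im G(\gamma_k+\ii\eta))^{1/2}A(\Im G(\gamma_k+\ii\eta'))^{1/2}\|^4\prec N^2R^{-1/2}.
\]
Split the spectrum into $O(\log N)$ shells on which $w\sim N\eta$. On each shell, $Nw^{-1}\lesssim\Im G(\gamma_k+\ii\eta)$. This proves the first claim, and $R=K$ gives the bound on $\|\hat a_l\|$.

For the traces let $\eta=\sqrt K/N$. The quantity $\av{(G_r-M)A}$ is initially $O_\prec(1/(Nt))$. By \eqref{eq:two}, its quadratic variation has rate $O_\prec((N\eta_r)^{-2})$ and its drift is $O_\prec((N\eta_r)^{-1}+N^{-3/2}\eta_r^{-2})$. So its terminal value is $O_\prec(N^{-1}\eta^{-1/2})$. Also $\av{A\Im M(z)}=O(K/N)$.

Next, $\mathring A_l$ and $\mathring A_{l'}$ satisfy the conditions of Proposition \ref{prop:known}(d) after adding scalars of size $O(K/N)$. By \eqref{eq:two}, these scalars change the trace by $O_\prec(KN^{-1/2})$. Thus, by \eqref{eq:Q},
\[
\av{\Im G_1\mathring A_l\Im G_2\mathring A_{l'}}=\pi^2\delta_{ll'}+O_\prec(K^{-1/4}).
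\]
Put $\tilde\Pi=\pi^{-1}\int_{\gamma_{k-K}}^{\gamma_{k+K}}\Im G(E+\ii\eta)\,\dif E$. The interval has length $(1+O(K/N))\,2K/(N\rho_x)$. Integration gives
\[
\Tr\tilde\Pi\mathsf a_l\prec K^{3/4},\qquad\Tr\tilde\Pi\mathsf a_l\tilde\Pi\mathsf a_{l'}=4K^2\big(\delta_{ll'}+O_\prec(K^{-1/4})\big).
\]
By rigidity, $\|\tilde\Pi-\Pi_K\|_1\prec K^{1/2}$, and $\tilde\Pi_{ii}\lesssim K^{3/2}|i-k|^{-2}$ for $|i-k|\ge2K$. By Proposition \ref{prop:known}(b), replacing $\tilde\Pi$ by $\Pi_K$ therefore changes the two traces by $O_\prec(K^{1/2})$ and $O_\prec(K^{3/2})$, respectively. \qed

\subsection{Proof of Lemma \ref{lem:rep}}\label{app:rep}
Use \eqref{eq:dens} with $\tau=t$ and fixed eigenvectors. Let $\eta=N^{-1+\epsilon}$. Let $\psi$ equal $1$ below $\gamma_k+\eta$, vanish above $\gamma_k+2\eta$, and be linear in between. For $\alpha\in[\alpha_0,2\alpha_0]$ with $\alpha_0=tN^{-1-2\epsilon}$, consider the map
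\[
\lambda_i\mapsto\lambda_i+\alpha\psi(\lambda_i)\mathbf 1(i>j).
\]
It is injective and preserves the order. Let $\mathcal O$ be the event that rigidity holds with error $N^{-1+\epsilon/2}$ and that $\|H\|+\|Y\|\lesssim1$. On $\mathcal O$, only $O(N^\epsilon)$ eigenvalues move.

Distances between $\lambda_i$ and $\lambda_{i'}$ with $i\le j<i'$ do not decrease. Any other distance shrinks at most by the factor $1-\alpha\min(\eta^{-1},|\lambda_i-\lambda_{i'}|^{-1})$, and only if one of its endpoints moves. These factors, the Jacobian and the Gaussian weight together lose at most $\exp(C\alpha t^{-1}N^{1+\epsilon}\log N)\lesssim1$. If $\ell_j\le u$, the factor of the pair $(j,j+1)$ gains at least $(N\alpha_0/u)^2$. Hence
\[
\PP(\mathcal O,\ \ell_j\le u)\lesssim\Big(\frac u{N\alpha_0}\Big)^2\PP\big(\ell_j\in[N\alpha,N\alpha+u]\big).
\]
Averaging over $\alpha$ gives the bound $C(u/(N\alpha_0))^3$, which proves the first claim.

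For the second claim take $\psi\equiv1$, so that no distance decreases. Let $R\ge1$ and restrict to $\|W\|\le R$. In the Gaussian divisible case, also condition on $W'$ and restrict to $\|W'\|\le R$. In a neighbourhood of this set, the logarithm of the density of $W$ is Lipschitz with constant $(NR)^C$. The same argument with $\alpha_0=(NR)^{-C-1}$ gives
\[
\PP(\ell_j\le u)\le(NR)^{C'}u^3+C_q(\sqrt N/R)^q\qquad\text{for every }q.
\]
The choice $R=\sqrt Nu^{-1/(10C')}$ yields $\PP(\ell_j\le u)\le N^{C''}u^{2.9}$ for $u\le1$. \qed

\subsection{Positivity of $\sigma$}\label{app:pos}
Let $W,U_l,U_l'$ be independent GUE matrices. On the torus $\R^3/2\pi\mathbf Z^3$ consider
\[
H(y)=W+\sum_{l=1}^3(U_l\cos y_l+U_l'\sin y_l).
\]
Let $c(y,r)$ be the Chern number of $P_k$ on the sphere with centre $y$ and radius $r\le2$. By stationarity, $V(r)=\E c(y,r)^2$ does not depend on $y$. Suppose that $\sigma=0$. Apply the variance estimate of Section \ref{sec:end} conditionally on the deformation, using Example \ref{ex}, and use \eqref{eq:52} on the exceptional event. This gives
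\begin{equation}\label{eq:contra}
V(r)\le N^{1-c}\qquad\text{for }1\le r\le2\text{ and }N/4\le k\le3N/4.
\end{equation}

We compare large and small spheres as in \cite{Beck}. By Lemma \ref{lem:rep}, the form $\omega$ is almost surely integrable on the torus. Its flux $c(\cdot,r)$ has the Fourier coefficients $\widehat{\dif\omega}(q)\,b_r(q)$, $q\in\mathbf Z^3$. Here $\widehat{\dif\omega}(0)=0$, and
\[
b_r(q)=4\pi|q|^{-3}\big(\sin r|q|-r|q|\cos r|q|\big)
\]
is the Fourier transform of the ball. For $q\ne0$ we have $|b_{r_0}(q)|^2\lesssim r_0^2|q|^{-4}\lesssim r_0^2\int_1^2|b_r(q)|^2\dif r$. By Parseval's identity,
\begin{equation}\label{eq:beck}
V(r_0)\lesssim r_0^2\int_1^2V(r)\,\dif r.
\end{equation}
Take $r_0=\varrho N^{-1/2}$ with $\varrho=N^{-c/8}$. We show that $V(r_0)\gtrsim\varrho^6$ for some admissible $k$. This contradicts \eqref{eq:contra} and \eqref{eq:beck}.

The matrix $H(0)/2$ is GUE; let $\rho_j$ be its correlation functions. The sine kernel asymptotics give $\rho_2(x,x')\gtrsim N^4|x-x'|^2$ for $|x|\le1/2$ and $N|x-x'|\sim\varrho^2$. By Fischer's determinant inequality, $\rho_3(x,x',x'')\le\rho_2(x,x')\rho_1(x'')$. So the expected number of such pairs with no third eigenvalue within distance $1/(5N)$ is at least of order $N\varrho^6$. Hence there is $k\in[N/4,3N/4]$ such that, with probability $\gtrsim\varrho^6$, the matrix $H(0)$ has $N(\lambda_{k+1}-\lambda_k)\lesssim\varrho^2$ and all its other eigenvalues are at distance $\gtrsim1/N$ from these two. We work on this event.

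Let $H_0$ be $H(0)$ with $\lambda_{k+1}$ moved to $\lambda_k$. Put $\Pi=P_k+P_{k+1}$ and $X=H(y)-H_0$. The $U_l'$ are independent of $H(0)$, so $\|X\|_{H_0}\prec\varrho$ uniformly for $|y|=r_0$. Expand the resolvent on a circle of radius $c'/N$ around $\lambda_k$, as in Lemma \ref{lem:pert}. The spectral projection $\Pi(y)$ onto the two levels satisfies $\Pi(y)=\Pi+O_\prec(\varrho)$, and
\[
N(H(y)-\lambda_k)\Pi(y)=N\Pi X\Pi+O_\prec(\varrho^2)=\varrho\sum_l\frac{y_l}{|y|}\sqrt N\,\Pi U_l'\Pi+O_\prec(\varrho^2).
\]
The matrices $\sqrt N\,\Pi U_l'\Pi$ are independent $2\times2$ Gaussian matrices with entries of unit variance. With conditional probability bounded below, their traceless parts are within $1/10$ of the three Pauli matrices.

Identify the ranges of $\Pi(y)$ and $\Pi$ by the polar part of $\Pi\,\Pi(y)$. The resulting family of $2\times2$ matrices is homotopic, through matrices with simple spectrum, to the Pauli family on the sphere. Its lower eigenline is therefore a Hopf bundle, and $|c(0,r_0)|=1$. Thus $V(r_0)\gtrsim\varrho^6$. \qed

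\end{document}
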